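\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\bk}{\Bbbk}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\muP}{\mu\mathrm{P}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sHom}{\mathscr{H}\!\mathit{om}}
\newcommand{\muhom}{\mu\mathit{hom}}
\newcommand{\MS}{\mathrm{SS}}
\newcommand{\dMS}{\dot{\mathrm{SS}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IC}{IC}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[The codimension-three conjecture]{The codimension-three conjecture for modular perverse sheaves}
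\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that microlocal perverse sheaves with coefficients in an arbitrary field extend uniquely across subsets of codimension three of a complex Lagrangian, and that their subobjects extend across codimension two. For complex coefficients this is a theorem of Kashiwara and Vilonen, proved with microdifferential operators; our proof is topological.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $X$ be a complex manifold, $\Lambda\subset T^*X$ a conic complex Lagrangian subset, and $\bk$ a field of any characteristic. The microlocal perverse sheaves with coefficients in $\bk$ and support in $\Lambda$ form a stack $\muP_\Lambda$ on $\Lambda$ (see \S\ref{ss:def}).

Let $U\subset\Lambda$ be open and let $Y\subset U$ be a closed analytic subset. Our main result, theorem \ref{thm:main}, says that
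\[
\muP_\Lambda(U)\longrightarrow\muP_\Lambda(U\setminus Y)
\]
is an equivalence of categories when $Y$ has codimension at least three in $\Lambda$. When $Y$ has codimension two, this functor is fully faithful and its essential image is stable under subobjects. The set $U$ may meet the zero section.

\subsection{Motivation}
Perverse sheaves with microsupport in $\Lambda$ are the global sections of $\muP_\Lambda$. One can therefore try to describe them by working on $\Lambda$ instead of $X$. The smooth locus contributes local systems, the singularities of codimension one contribute maps between these, and those of codimension two contribute relations. This is the approach of Gelfand--MacPherson--Vilonen \cite{GMV}, and Braden followed it for Grassmannians \cite{Br}. The codimension-three conjecture predicts that deeper singularities contribute nothing.

Kashiwara and Vilonen \cite{KV} proved the conjecture for holonomic microdifferential systems, along with the statement on subobjects. By the microlocal Riemann--Hilbert correspondence \cite{An,Wa2}, this gives the case $\bk=\C$. Their argument rests on extension theorems for coherent analytic sheaves, so it does not apply to modular coefficients. The stack itself is available over any field \cite{Wa1,CKNS}, and its modular version is relevant to decomposition numbers \cite{VW}. Full faithfulness in codimension two is a familiar consequence of the perversity of $\muhom$ \cite[\S 10.3]{KS}. To our knowledge, the extension of objects and of subobjects was open for every field of positive characteristic.

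\subsection{Power maps}
Our strategy resembles Gouttard's treatment \cite[\S\S 2.2--2.3]{Go} of Verdier's monodromy \cite{Ve}. There, a complex which is only locally constant along the orbits of a torus is trivialized along them. One computes morphisms in an inductive limit, so that they exist at a finite stage. One then climbs a tower of truncations, composing with the power map $e_m:z\mapsto z^m$ for larger and larger $m$.

We use analogous steps to turn a microlocal object into an actual sheaf. The reason why $e_m$ helps is different. In \cite{Go} it multiplies a torsion class by $m$. Here it contracts the polydisc while preserving its boundary, and it enters only through the weights of \S\ref{ss:weights}. We need no finiteness of monodromy, and hence no assumption on $\bk$.

\subsection{Filtered local systems}
Section \ref{s:fil} introduces filtered local systems and their truncations $\Fil_\phi$, indexed by functions $\phi\geq0$. Large $\phi$ gives actual sheaves and $\phi=0$ gives microlocal objects. These are close relatives of Stokes filtered local systems \cite{Sa}. The extra real variable is Tamarkin's \cite{Ta}, and lemma \ref{lem:limit} is an elementary form of Guillermou's doubling \cite{Gu}. Lifting by increasing the level of truncation is familiar from Floer theory \cite{FOOO}.

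\subsection{Vanishing and extension}
In section \ref{s:van} we show that, for \emph{plurisubharmonic} $\phi$, the obstruction groups vanish below the complex dimension. This is a version of the Morse-theoretic arguments of \cite{AF,AN}. Objects are obstructed in $H^2$, which accounts for the number three. Section \ref{s:ext} combines this with the power maps.

\subsection{Microlocal perverse sheaves}
Section \ref{s:mu} identifies $\muP_\Lambda$ with $\Fil_0$, after a reduction to generic position as in \cite{KK,KV}, and proves the theorem. We end with applications. One of them fails in characteristic zero: if the conormal variety of $Z\subset X$ is smooth in codimension two, then $\IC(Z,\F_2)$ has irreducible characteristic cycle. Irregular microdifferential systems, which are covered by \cite{KV}, are not considered here.

\section{Filtered local systems}\label{s:fil}

\subsection{Preliminaries}\label{ss:prelim}
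All sheaves are sheaves of $\bk$-vector spaces. We write $\MS(F)$ for the microsupport of $F$ and $\dMS(F)$ for its part outside the zero section. A complex covector is identified with its real part. We use freely the estimates of \cite[\S 5.4]{KS} for proper direct images, non-characteristic inverse images and $R\sHom$. We also need three results about a complex $F$ on a real manifold $M$.
\begin{enumerate}
\item[(A)] Let $M$ be a vector space and $\gamma\subset M$ a closed convex cone. If $F$ is pulled back from the topology formed by the open sets $O$ with $O+\gamma=O$, then every covector in $\MS(F)$ is nonpositive on $\gamma$ \cite[\S\S 3.5, 5.2]{KS}.
\item[(B)] (Refined cut-off, \cite[\S 5.2]{KS}.) Let $K\subset T^*_xM$ be a proper closed convex cone, $O\subset K$ an open cone, and $W$ a conic neighborhood of $K\cap\dMS(F)$. There is a morphism $F'\to F$ which is an isomorphism on $O$ and satisfies $\dMS(F')\cap T_x^*M\subset W$.
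\item[(C)] (Involutivity, \cite[\S 6.5]{KS}.) Let $\Omega\subset T^*M$ be open. If a smooth function vanishes on $\MS(F)\cap\Omega$, this set is a union of maximal integral curves in $\Omega$ of its Hamiltonian vector field.
\end{enumerate}

Let $B$ be a complex manifold of dimension $n$. A \emph{spectral cover} of $B$ is a closed analytic subset $\Sigma$ of $T^*B\times\C=\{(b,\xi,u)\}$ which is finite over $B$ (proper with finite fibres) and on whose smooth locus $du-\xi\,db$ vanishes. This form then vanishes on every submanifold contained in $\Sigma$. Hence
\[
\Sigma-\Sigma=\{(b,\xi'-\xi,u'-u)\mid (b,\xi,u),(b,\xi',u')\in\Sigma\}
\]
is again a spectral cover. So is the image of $\Sigma|_{B'}$ in $T^*B'\times\C$, for a complex submanifold $B'$. We set
\[
\widehat\Sigma=\{(b,\re u;\lambda\xi,-\lambda)\mid (b,\xi,u)\in\Sigma,\ \lambda>0\}\subset T^*(B\times\R).
\]
The image of $\widehat\Sigma$ in $B\times\R$ is the \emph{front}. The coordinates on $T^*\R$ are $(t;\tau)$.

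A point of $B$ is \emph{ordinary} if, near it, $\Sigma$ is the union of the graphs of $(df_i,f_i)$ for finitely many holomorphic functions $f_i$, and any two of the $\re f_i$ are either identical or nowhere equal. The other points lie in the branch locus or in the zero sets of the nonzero real analytic functions $\re(f_i-f_j)$. So the part of $\Sigma$ above them is contained in a countable union of real submanifolds of dimension $<2n$.

\subsection{Definition}
Let $\pr:B\times\R\to B$ be the projection.

\begin{defn}
A \emph{filtered local system} for $\Sigma$ on an open set $U\subset B$ is a local system $V$ of finite rank on $U$, together with a subsheaf $E\subset\pr^{-1}V$, such that $\dMS(E)\subset\widehat\Sigma$ and, for each $b$, we have $E_{b,t}=0$ for $t\ll0$ and $E_{b,t}=V_b$ for $t\gg0$.
\end{defn}

Since $\tau\neq0$ on $\widehat\Sigma$, the submanifolds $B'\times\R$ are non-characteristic. Thus filtered local systems restrict to complex submanifolds $B'$. Moreover, a complex with $\dMS\subset\widehat\Sigma$ is constant on each interval $\{b\}\times(a,a']$ whose interior misses the front. The subspaces $E_{b,t}$ therefore form a finite increasing filtration, and we can write
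\[
E_{b,t}=\{v\in V_b\mid \nu_b(v)<t\}.
\]
Here $\nu_b(0)=-\infty$, and $(b,\nu_b(v))$ lies in the front for $v\neq0$. Splitting the filtration writes $E|_{\{b\}\times\R}$ as a sum of sheaves $\bk_{\{t>a\}}$.

Off the front, $E_{b,t}$ is locally independent of $(b,t)$. It follows that \emph{$b\mapsto\nu_b(v)$ is continuous} for each nonvanishing local section $v$ of $V$. Near a point of the front above an ordinary point, $E$ is the sum of a constant sheaf and of copies of one sheaf $\bk_{\{t>\re f_i\}}$.

For a second filtered local system $(V',E')$ and a linear map $g:V_b\to V_b'$, put
\[
\nu_b(g)=\max_{v\neq0}\big(\nu_b(gv)-\nu_b(v)\big).
\]
We have $\nu_b(g'g)\leq\nu_b(g')+\nu_b(g)$.

\begin{lem}\label{lem:hom}
The subspaces $\{g\mid\nu_b(g)<t\}$ are the stalks of a subsheaf $H$ of $\pr^{-1}\sHom(V,V')$, which is a filtered local system for $\Sigma-\Sigma$.
\end{lem}

\begin{proof}
Let $p,q,\sigma:U\times\R^2\to U\times\R$ send $(b,r,t)$ to $(b,r)$, $(b,t)$ and $(b,r+t)$ respectively. Set
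\[
P=R\sHom\big(p^{-1}E,\sigma^{-1}(\pr^{-1}V'/E')\big).
\]
The microsupports of the two arguments meet only in the zero section. So $\MS(P)$ consists of covectors $(\lambda'\xi'-\lambda\xi,\lambda-\lambda',-\lambda')$ with $\lambda,\lambda'\geq0$. Here $(b,\xi,u)\in\Sigma$ and $r=\re u$ if $\lambda>0$, while $(b,\xi',u')\in\Sigma$ and $r+t=\re u'$ if $\lambda'>0$. The map $q$ is proper on the support of $P$, and only $\lambda=\lambda'$ contributes to the direct image. Hence $\dMS(Rq_*P)\subset\widehat{\Sigma-\Sigma}$.

The inclusion $i$ of $\{b\}\times\R^2$ is non-characteristic for $P$ and for its second argument. On these, $i^!$ agrees with $i^{-1}$ up to a shift, so the formation of $P$ commutes with $i^{-1}$. For summands $\bk_{\{t>a\}}$ of $E$ and $\bk_{\{t>a'\}}$ of $E'$ above $b$, we get $\bk_{\{r\geq a,\ r+t\leq a'\}}$, with direct image $\bk_{\{t\leq a'-a\}}$. Thus $Rq_*P$ is a sheaf, and the natural map $\pr^{-1}\sHom(V,V')\to Rq_*P$ is surjective with kernel $H$.
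\end{proof}

\subsection{Truncated categories}
A morphism $E\to E'$ is a map $g:V\to V'$ with $\nu_b(g)\leq0$ for all $b$. Equivalently, it is a map of sheaves $E\to E'$. We obtain a stack $\Fil$ on $B$.

For a continuous real function $\alpha$, let $\sI_\alpha(E,E')\subset\sHom(V,V')$ be the pullback of $H$ along $b\mapsto(b,-\alpha(b))$. Its stalk at $b$ is $\{g\mid\nu_b(g)<-\alpha(b)\}$, and $\sI_\alpha\sI_\beta\subset\sI_{\alpha+\beta}$. For $\phi\geq0$, the sheaves $\sI_\phi$ form a two-sided ideal of $\Fil$.

\begin{defn}
Let $\phi\geq0$ be continuous on $U$. We denote by $\Fil_\phi$ the stack on $U$ associated with the quotient of $\Fil$ by $\sI_\phi$.
\end{defn}

For $\phi\leq\phi'$ there is a functor $\Fil_{\phi'}\to\Fil_\phi$, and ``lifting'' always refers to these functors.

\begin{lem}\label{lem:limit}
The category $\Fil_0(U)$ is the inductive limit of the $\Fil_\phi(U)$, as $\phi$ decreases through the continuous strictly positive functions. In other words, objects, morphisms and equalities of morphisms lift to some $\phi>0$.
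\end{lem}

\begin{proof}
An object is given by filtered local systems $E_i$ on an open cover $(U_i)$ and by gluing maps modulo $\sI_0$. By paracompactness we may assume that the cover is locally finite and that the gluing maps are represented by morphisms $g_{ij}$, with $g_{ii}=\mathrm{id}$. The cocycle condition reads $\nu_b(g_{ij}g_{jk}-g_{ik})<0$. Choose a cover $(U_i')$ with $\overline{U_i'}\subset U_i$. By continuity of $\nu$ and local finiteness, there is a continuous $\phi>0$ such that $\nu_b(g_{ij}g_{jk}-g_{ik})<-\phi(b)$ on the triple intersections of the $U_i'$. The same data then define an object of $\Fil_\phi(U)$. Morphisms and their equalities are also expressed by locally finite families of inequalities $\nu_b<0$, so the same argument applies.
\end{proof}

Let $M,N\in\Fil_\phi(U)$, and let $\alpha\leq\beta\leq\alpha+\phi$ be continuous. The ideal $\sI_\phi$ acts by zero on both sides of $\sI_\alpha/\sI_\beta$. So these quotients, computed with local representatives of $M$ and $N$, glue to a sheaf $\sA_{\alpha,\beta}(M,N)$ on $U$.

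\begin{lem}\label{lem:obs}
Let $\phi\leq\phi'\leq2\phi$, write $\sA=\sA_{\phi,\phi'}$, and let $M,N\in\Fil_\phi(U)$.
\begin{enumerate}
\item Given lifts of $M$ and $N$ to $\Fil_{\phi'}(U)$, the obstruction to lifting a morphism $M\to N$ lies in $H^1(U,\sA(M,N))$. Two lifts differ by an element of $H^0(U,\sA(M,N))$.
\item There is a class $o(M)\in H^2(U,\sA(M,M))$ which vanishes if and only if $M$ lifts. For $g:M\to N$ we have $g\circ o(M)=o(N)\circ g$.
\end{enumerate}
\end{lem}

\begin{proof}
The functor $\Fil_{\phi'}\to\Fil_\phi$ is locally essentially surjective. It is surjective on sheaves of morphisms, with kernel the square-zero ideal $\sA$. This gives (1). For (2), choose local lifts of $M$ and lifts $m_{ij}$ of its gluing maps. Then $m_{ij}m_{jk}-m_{ik}$ is a \v Cech cocycle with values in $\sA(M,M)$, and changing the $m_{ij}$ changes it by an arbitrary coboundary. Let $o(M)$ be its class. If $n_{ij}$ are similar lifts for $N$ and $g_i$ are local lifts of $g$, the coboundary of $g_im_{ij}-n_{ij}g_j$ represents $g\circ o(M)-o(N)\circ g$.
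\end{proof}

\section{Plurisubharmonic truncations}\label{s:van}

\subsection{The vanishing proposition}

\begin{prop}\label{prop:van}
Let $U\subset\C^n$ be open. Let $\phi,\phi'$ be continuous plurisubharmonic functions on $U$ which agree outside a compact set and satisfy $0<\phi\leq\phi'<2\phi$. For $M,N\in\Fil_\phi(U)$ we have
\[
H^i\big(U,\sA_{\phi,\phi'}(M,N)\big)=0\qquad\text{for }i<n.
\]
\end{prop}

We first treat smooth functions in general position.

\begin{lem}\label{lem:morse}
Keep $U,\phi,M,N$ as above. Let $\alpha,\beta$ be smooth plurisubharmonic functions on $U$ which agree outside a compact set and satisfy $\alpha\leq\beta\leq\alpha+\phi$. For almost every real affine function $a$ on $\C^n$, we have $H^i(U,\sA_{\alpha+a,\beta+a}(M,N))=0$ for $i<n$.
\end{lem}

\begin{proof}
Put $\psi_s=(1-s)\beta+s\alpha+a$. Call $(b,s)\in U\times\R$ \emph{critical} if some $(b,\xi,u)\in\Sigma-\Sigma$ satisfies
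\[
\re u+\psi_s(b)=0,\qquad \xi+d\psi_s(b)=0.
\]
The critical set is closed.

\emph{Choice of $a$.} The two equations determine $a\in\R^{2n+1}$ as a smooth function of $(b,\xi,u)$ and $s$. By counting dimensions, for almost every $a$ all critical points lie above ordinary points of $\Sigma-\Sigma$. There they are zeros of maps $(g,d_bg)$, where $g(b,s)=\re f(b)+\psi_s(b)$ and $f$ is holomorphic. By Sard's theorem, we may also assume that these zeros are nondegenerate. This means that $\partial_sg=\alpha-\beta$ is nonzero and that the Hessian of $g$ in $b$ is nondegenerate. In particular $U\times[0,1]$ contains finitely many critical points.

\emph{A family of sheaves.} Take local representatives of $M$ and $N$, and let $H$ be as in lemma \ref{lem:hom}. Set $\gamma(b,s)=(b,-\psi_s(b))$ and $\gamma_0(b,s)=\gamma(b,0)$. On $U\times[0,1]$, the quotients $\gamma^{-1}H/\gamma_0^{-1}H$ glue to a sheaf $G$ with compact support. Its restriction to $U\times\{s\}$ is $\sA_{\psi_s,\psi_0}(M,N)$. Let $K$ be the derived direct image of $G$ on $[0,1]$. Then $K_0=0$, and we must show that $K_1\in D^{\geq n}$.

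The pullback of a covector $(\lambda\xi,-\lambda)$ by $\gamma$ has $U$-component $\lambda(\xi+d\psi_s)$. At a non-critical point, $\gamma$ is therefore non-characteristic for $H$, and $\pm ds\notin\MS(\gamma^{-1}H)$. The sheaf $\gamma_0^{-1}H$ is pulled back from $U$. Hence $K$ is locally constant on $(0,1)$ away from the finitely many critical values.

For $s_0\in[0,1]$, let $K_{s_0\pm}$ be the stalks just to the right and to the left of $s_0$; at an endpoint we use only the side which exists. By proper base change,
\begin{equation}\label{eq:cone}
\mathrm{cone}(K_{s_0}\to K_{s_0\pm})\cong R\Gamma\big(U,(R\Gamma_{\{\pm(s-s_0)\leq0\}}G)|_{s=s_0}\big)[1].
\end{equation}
The stalks of the complex on the right can be computed with $\gamma^{-1}H$ in place of $G$. They vanish at non-critical points.

\emph{Critical points.} Near a critical point $(b_0,s_0)$, the sheaf $\gamma^{-1}H$ is the sum of a constant sheaf and of copies of
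\[
\bk_{\{g<0\}}=\bk_{\{s-s_0>Q(b)\}},\qquad Q=g(\cdot,s_0)/(\beta-\alpha).
\]
The function $Q$ vanishes at $b_0$ and has a Morse singularity there, of the same index $\iota$ as $g(\cdot,s_0)$. The latter function is plurisubharmonic, so its Hessian is not negative definite on any complex line. Thus $\iota\leq n$.

Let $\Delta$ be a small ball in Morse coordinates, and let $J_\pm$ be a small open interval on the corresponding side of $s_0$. Each copy contributes to \eqref{eq:cone} the cohomology of $\Delta\times J_\pm$ relative to the closed subset $\{s-s_0\leq Q\}$. For $J_-$ this subset is contractible, and the contribution is zero. For $J_+$ it is homotopy equivalent to $\{Q>0\}\simeq S^{2n-\iota-1}$, and the contribution is $\bk$ in degree $2n-\iota\geq n$.

Thus $K_{s_0}\cong K_{s_0-}$, and the cone of $K_{s_0}\to K_{s_0+}$ lies in $D^{\geq n}$. Starting from $K_0=0$, we obtain $K_1\in D^{\geq n}$.
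\end{proof}

\subsection{Proof of the vanishing proposition}

\begin{proof}[Proof of proposition \ref{prop:van}]
Choose a relatively compact open set $U'\subset U$ containing the support of $\phi'-\phi$. Convolution with radial mollifiers gives smooth plurisubharmonic functions $\alpha_j\leq\beta_j$ on $U'$, decreasing uniformly to $\phi$ and $\phi'$. For $j$ large, $\beta_j-\alpha_j\leq\phi$ and this difference is supported in a fixed compact subset of $U'$. Choose $a_j$ as in lemma \ref{lem:morse}, with $2^{-j-1}<a_j<2^{-j}$ on $U'$. The sheaves $\sI$ are defined by strict inequalities, so
\[
\sA_{\phi,\phi'}(M,N)|_{U'}=\varinjlim_j\sA_{\alpha_j+a_j,\beta_j+a_j}(M,N).
\]
Cohomology commutes with this limit, because the supports lie in a fixed compact set.
\end{proof}

\begin{cor}\label{cor:van}
Let $U=U_1\times U_2$ with $U_1\subset\C^c$ and $U_2\subset\C^{n-c}$ open. Let $\phi,\phi'$ be functions on $U_1$ as in proposition \ref{prop:van}, viewed as functions on $U$. For $M,N\in\Fil_\phi(U)$, we have $H^i(U,\sA_{\phi,\phi'}(M,N))=0$ for $i<c$.
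\end{cor}

\begin{proof}
The support of this sheaf is proper over $U_2$. Its restriction to $U_1\times\{w\}$ is the sheaf attached to the restrictions of $M$ and $N$. By proper base change and proposition \ref{prop:van}, its derived direct image on $U_2$ lies in $D^{\geq c}$.
\end{proof}

\section{Extension across a submanifold}\label{s:ext}

In this section, $D\subset\C^c$ and $D'\subset\C^{n-c}$ are the open unit polydiscs, with $c\geq1$ and coordinates $(z,w)$. The manifold $B$ is an open neighborhood of $\overline D\times\overline{D'}$, and $Z=\{z=0\}$. We assume that $\Sigma$ has a single point above the origin, and we set $U=(D\setminus0)\times D'$.

\subsection{Power maps and weights}\label{ss:weights}
Let $h(z)=\log\max_i|z_i|$ and $e_m(z)=(z_1^m,\dots,z_c^m)$. The function $h_m=1+h/m$ is plurisubharmonic on $D\setminus0$, and $h_m\circ e_m=1+h$. So the $h_m$ all become the same function on the source of $e_m$, while the regions $\{h_m>1/2\}=e_m(\{h>-1/2\})$ exhaust $D\setminus0$.

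\begin{lem}\label{lem:weights}
Let $\phi>0$ be continuous on $B\setminus Z$. There are functions $\theta_0\leq\theta_1\leq\cdots$ on $D\setminus0$ and a polydisc $W\subset D\times D'$ centred at the origin such that:
\begin{enumerate}
\item $\theta_0\leq\phi$ on $U$;
\item each pair $(\theta_j,\theta_{j+1})$ satisfies the assumptions of proposition \ref{prop:van};
\item $W\setminus Z$ is an increasing union of open sets $W_j$ on which $\Fil_{\theta_j}=\Fil$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i\geq1$, let $\epsilon_i>0$ be the minimum of $\phi$ on $\{-i\leq h\leq0\}\times\overline{D'}$. The function
\[
\chi(x)=\sum_{i\geq1}\frac{\epsilon_i}{2^i\,i}\max(x+i,0)\qquad(x\leq0)
\]
is positive, increasing and convex. Hence $\phi_0=\chi\circ h$ is positive and plurisubharmonic, and $\phi_0\leq\phi$. Put $\delta=\chi(-1)$ and
\[
\phi_m=\max(\phi_0,\delta h_m)\qquad(m\geq1).
\]
These functions are plurisubharmonic and increase with $m$. We have $\phi_m=\phi_0$ outside the compact set $\{-m\leq h\leq-1\}$, on which $\phi_0$ has a positive lower bound. By inserting finitely many convex combinations between $\phi_m$ and $\phi_{m+1}$, we get a sequence $(\theta_j)$ satisfying (1) and (2).

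Choose $W$ so small that any two values of $u$ on $\Sigma|_W$ differ by less than $\delta/2$. Then $\nu_b(g)>-\delta/2$ for every $b\in W$ and every nonzero $g$. So $\sI_{\theta_j}$ vanishes on $W_j=(W\setminus Z)\cap\{\theta_j>\delta/2\}$. These sets exhaust $W\setminus Z$, since $h_m\to1$.
\end{proof}

\subsection{Lifting}
Call a morphism of $\Fil_0$ \emph{injective} if it induces injective maps on the associated graded spaces of the filtrations $\nu_b$, for a dense set of points $b$.

\begin{prop}\label{prop:lift}
Let $E,E'\in\Fil(B)$ and $N\in\Fil_0(B\setminus Z)$. Below, $W$ is a sufficiently small polydisc centred at the origin, depending on the data.
\begin{enumerate}
\item A morphism $E\to E'$ which vanishes in $\Fil_0(B\setminus Z)$ is zero on $W$.
\item If $c\geq2$, every morphism $E\to E'$ in $\Fil_0(B\setminus Z)$ lifts to $\Fil(W\setminus Z)$.
\item If $c\geq3$, then $N$ lifts to $\Fil(W\setminus Z)$.
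\item If $c\geq2$ and there is an injective morphism $N\to E$ in $\Fil_0(B\setminus Z)$, then $N$ lifts to $\Fil(W\setminus Z)$.
\end{enumerate}
\end{prop}

\begin{proof}
By lemma \ref{lem:limit}, the given equality, morphism or object lifts to $\Fil_\phi(B\setminus Z)$ for some $\phi>0$. In (4) we lift both $N$ and the morphism. Take $(\theta_j)$ and $W$ from lemma \ref{lem:weights}, so that we have a lift to $\Fil_{\theta_0}(U)$. It suffices to lift successively from $\theta_j$ to $\theta_{j+1}$. Indeed, we then get compatible data in the categories $\Fil(W_j)$, and these glue. In (1) we also use that a map of local systems vanishing on $W\setminus Z$ vanishes on $W$.

In cases (1), (2) and (3), the step from $\theta_j$ to $\theta_{j+1}$ follows from lemma \ref{lem:obs} and from the vanishing of $H^0$, $H^1$ and $H^2$ respectively in corollary \ref{cor:van}.

For (4), write $\theta=\theta_j$ and $\sA=\sA_{\theta_j,\theta_{j+1}}$, and let $g:N\to E$ be the lift to $\Fil_\theta(U)$. Represent it locally by a morphism $g:(V_1,E_1)\to(V,E)$ of $\Fil$. By injectivity, $\nu_b(gv)=\nu_b(v)$ for a dense set of $b$, hence for all $b$ by continuity. Therefore $E_2=E/gE_1$ is a subsheaf of $\pr^{-1}(V/gV_1)$. It is a filtered local system, and at each point $b$ the sequence of filtered vector spaces splits.

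We claim that $E_2$ is a cokernel of $g$ in $\Fil_\theta$. Let $k:E\to F$ be a germ at $b$ with $kg\in\sI_\theta$, and let $r$ be a filtered retraction of $g$ at $b$. Then $kgr$ is a germ of section of $\sI_\theta$, and $k-kgr$ factors through $E_2$. The factorization is unique modulo $\sI_\theta$, because composition with $E\to E_2$ preserves $\nu_b$. This proves the claim. The local cokernels thus glue to an object $Q\in\Fil_\theta(U)$.

The sequence
\[
0\to\sA(N,N)\to\sA(N,E)\to\sA(N,Q)\to0
\]
is exact, as it splits on stalks. By corollary \ref{cor:van} we have $H^1(U,\sA(N,Q))=0$, so the first map is injective on $H^2$. It sends $o(N)$ to $o(E)\circ g=0$. Hence $N$ lifts. Then $g$ lifts too, since $H^1(U,\sA(N,E))=0$.
\end{proof}

\subsection{Extension of filtered local systems}

\begin{lem}\label{lem:ext}
Let $c\geq2$, and let $W\subset D\times D'$ be a polydisc centred at the origin. Then $\Fil(W)\to\Fil(W\setminus Z)$ is an equivalence.
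\end{lem}

\begin{proof}
Local systems on $W\setminus Z$ are constant. The condition $\nu_b(g)\leq0$ extends to $Z$ by continuity, so the functor is fully faithful.

Let $(V,E)\in\Fil(W\setminus Z)$, and let $C>0$ bound $|\xi|$ on $\Sigma|_W$. Fix $v\neq0$ in $V$. Along a segment avoiding $Z$ and the branch locus, $\nu_b(v)$ is a continuous selection from finitely many $C$-Lipschitz functions $\re f_i$. It is therefore $C$-Lipschitz. Almost every segment is of this kind, so $b\mapsto\nu_b(v)$ extends to a $C$-Lipschitz function on $W$.

The sets $\{v\mid\nu_b(v)<t\}$ are subspaces for all $b\in W$. They define a subsheaf $\overline E\subset\pr^{-1}V$ on $W\times\R$, which extends $E$, vanishes for $t\ll0$ and is everything for $t\gg0$. Let $\gamma$ be the cone $\{t\geq C|b|\}$. The sheaf $\overline E$ is generated by the vectors $v$ on the sets $\{t>\nu_b(v)\}$, and these are the traces on $W\times\R$ of open sets stable under $\gamma$. By (A),
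\begin{equation}\label{eq:bound}
\MS(\overline E)\subset\{|\xi|\leq-C\tau\}.
\end{equation}

Suppose that $S=\dMS(\overline E)\setminus\widehat\Sigma$ contains a point $(b,t;\xi,\tau)$. Then $\tau\neq0$ by \eqref{eq:bound}. The set $S$ lies above $Z$, so every real linear function $y$ of $z$ vanishes on it. Only finitely many points of $\widehat\Sigma$ have the given $(b,t,\tau)$. Hence we can choose $y\neq0$ such that the line $(b,t;\xi+\R\,dy,\tau)$ misses $\widehat\Sigma$. By (C), this whole line lies in $S$, which contradicts \eqref{eq:bound}. So $\overline E\in\Fil(W)$.
\end{proof}

\section{Microlocal perverse sheaves}\label{s:mu}

\subsection{Definition}\label{ss:def}
Let $X$ be a complex manifold of dimension $n$, and let $\Lambda\subset T^*X$ be a locally closed, $\C^*$-stable, Lagrangian analytic subset. Let $p$ be a smooth point of $\Lambda$ above $x$, and let $F$ be a complex with $\MS(F)\subset\Lambda$ near $p$. The \emph{microstalk} of $F$ at $p$ is $(R\Gamma_{\{\re\varphi\geq0\}}F)_x$, where $\varphi$ is holomorphic, $\varphi(x)=0$, and the graph of $d\varphi$ meets $\Lambda$ transversally at $p$.

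The inertia index of three complex Lagrangian subspaces is zero, since multiplication by $\sqrt{-1}$ preserves them and reverses the real symplectic form. By \cite[\S 7.5]{KS}, the isomorphism class of the microstalk is therefore independent of $\varphi$ and locally constant in $p$.

For $\Omega\subset T^*X$ open, let $D^b(X;\Omega)$ be the quotient of $D^b(X,\bk)$ by the complexes whose microsupport misses $\Omega$. Consider the full subcategory of those $F$ such that $\MS(F)\cap\Omega\subset\Lambda$ and whose microstalks along $\Lambda\cap\Omega$ are finite dimensional and in degree zero.

\begin{defn}
The stack $\muP_\Lambda$ is the restriction to $\Lambda$ of the stack associated with this prestack. A morphism in $\muP_\Lambda$ is \emph{injective} if it is injective on microstalks.
\end{defn}

As in \cite{CKNS}, no condition is imposed on $F$ outside $\Omega$. Morphisms in the stalk at $p$ are given by $H^0\muhom(F,G)_p$ \cite[Theorem 6.1.2]{KS}. The version on the projectivized cotangent bundle is obtained by using only $\C^*$-stable open sets away from the zero section.

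\subsection{The equivalences}
Fix $p\in\Lambda$ and coordinates on $X$. By Kleiman's transversality theorem, a general Lagrangian subspace of $\C^{2n}$ meets the tangent cone of $\Lambda$ at $p$ only in $0$. So, for a general invertible symmetric matrix $A$, the point $p$ is isolated in its fibre for
\[
\pi:\Lambda\to\C^n,\qquad(x,\xi)\mapsto x+A\xi.
\]
Thus $p$ has arbitrarily small open neighborhoods $L$ in $\Lambda$ which $\pi$ maps finitely onto a ball $B$. For any open $L\subset\Lambda$ which is finite over an open set $B\subset\C^n$, put
\[
\Sigma=\{(x+A\xi,\ \xi,\ \tfrac12\langle\xi,A\xi\rangle)\mid(x,\xi)\in L\}\subset T^*B\times\C.
\]
On $\Sigma$ we have $du-\xi\,db=-\xi\,dx=0$, so it is a spectral cover. We identify $L$ with $\widehat\Sigma\cap\{\tau=-1\}$.

Define a stack $\mathscr M$ on $L$ in the same way as $\muP_\Lambda$, but using complexes on $B\times\R$ with microsupport in $\widehat\Sigma$. We require them to be microlocally isomorphic, above ordinary points, to finite sums of copies of $\bk_{\{t>\re f_i\}}$.

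\begin{lem}\label{lem:contact}
There is an equivalence $\muP_\Lambda|_L\cong\mathscr M$ which preserves microstalks.
\end{lem}

\begin{proof}
Let $q=(x,\xi)\in L$ and $\tilde q=(x,0;\xi,-1)\in T^*(X\times\R)$. The functor $F\mapsto F\boxtimes\bk_{\{0\}}$ from $D^b(X;q)$ to $D^b(X\times\R;\tilde q)$ is fully faithful, by the compatibility of $\muhom$ with closed embeddings \cite[\S 4.4]{KS}. Its essential image consists of the objects with microsupport in $\{t=0\}$ near $\tilde q$. For $\xi=0$ this is \cite[Proposition 6.6.1]{KS}. Otherwise, choose real coordinates with $\xi_1\neq0$. The constant sheaf on
\[
\{y_1=x_1+ts,\quad y_i=x_i\ (i>1)\}
\]
quantizes a contact transformation taking $\{t=0\}$ to the locus where the $ds$-component vanishes. It takes $F\boxtimes\bk_{\{0\}}$ to $F\boxtimes\bk_\R$, and \cite[Proposition 6.6.2]{KS} applies.

Next, consider the contact transformation of $\{\tau<0\}$ given by
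\[
(x,t;\xi,-1)\longmapsto(x+A\xi,\ t+\tfrac12\re\langle\xi,A\xi\rangle;\ \xi,-1).
\]
By \cite[Theorem 7.2.1]{KS}, it is quantized by the constant sheaf on the hypersurface $s-t=\frac12\re\langle A^{-1}(b-x),b-x\rangle$. It takes the cone over the points $\tilde q$ to $\widehat\Sigma$.

By \cite[Theorem 7.5.11]{KS}, microstalks are preserved up to a shift, which is a constant plus half an inertia index. The three Lagrangian subspaces involved contain the radial line. After reduction by this line they become $\{dx=0\}$, $T_q\Lambda$ and $\{dx+A\,d\xi=0\}$. These are complex, so the index is zero. The shift is thus the same on all components of $L$, and we remove it by shifting the kernel.
\end{proof}

\begin{prop}\label{prop:equiv}
The natural functor $\Fil\to\pi_*\mathscr M$ induces an equivalence $\Fil_0\cong\pi_*(\muP_\Lambda|_L)$. It identifies the two notions of injective morphism.
\end{prop}

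\begin{proof}
We check this on stalks at $b\in B$. The stalk of $\pi_*\mathscr M$ is the product of the $\mathscr M_q$ for $q\in\pi^{-1}(b)$.

\emph{Full faithfulness.} Let $E,E'$ be filtered local systems near $b$. They are $\R$-constructible by \cite[Theorem 8.4.2]{KS}. So we have Sato's triangle \cite[\S\S 4.3--4.4]{KS}
\[
R\sHom(E,\bk)\otimes E'\to R\sHom(E,E')\to R\dot\varpi_*\muhom(E,E')\xrightarrow{+1},
\]
where $\dot\varpi$ is the projection of the cotangent bundle minus its zero section. Apply $R\pr_*$ and take the stalk at $b$.

The first term vanishes below the front and is constant in $t$ above it, so we may compute its contribution on the line $\{b\}\times\R$. This line is non-characteristic. Summands $\bk_{\{t>a\}}$ of $E$ and $\bk_{\{t>a'\}}$ of $E'$ contribute $R\Gamma(\R,\bk_{\{t\geq a,\ t>a'\}})$, which is $\bk$ if $a'<a$ and zero otherwise. Hence the first term gives $\sI_0(E,E')_b$, in degree zero. We obtain the required exact sequence
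\[
0\to\sI_0(E,E')_b\to\Hom_{\Fil_b}(E,E')\to\bigoplus_{q\in\pi^{-1}(b)}H^0\muhom(E,E')_q\to0,
\]
in which $\Fil_b$ denotes the stalk of $\Fil$.

\emph{Essential surjectivity.} Let $q$ lie above $(b,t_0)$ and let $F\in\mathscr M_q$. It suffices to represent $F$ by a filtered local system whose microsupport avoids the other points of $\pi^{-1}(b)$.

Apply (B) to a narrow cone $K$ around the ray of $q$, taking for $O$ and $W$ its interior. We may then assume that $\dMS(F)$ meets the fibre at $(b,t_0)$ only in this ray. Since microsupports are closed, near $(b,t_0)$ the set $\dMS(F)$ lies in the part of $\widehat\Sigma$ close to the ray. Choose a small interval $J=[t_0-\eta,t_0+\eta]$, and then a ball $B'$ around $b$ over which the front of this part lies in $\{|t-t_0|<\eta/2\}$.

Set $F_0=R\pr_*(F|_{B'\times J})$. Constant complexes on half-open intervals have no compactly supported cohomology, so $F_0$ is the restriction of $F$ to $\{t=t_0-\eta\}$. In particular it is locally constant. The cone $E$ of $\pr^{-1}F_0\to F$ is isomorphic to $F$ at $q$ and vanishes below the front. Extend it to $B'\times\R$, constantly in $t$ at both ends.

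Put $V=R\pr_!E[1]$. The adjunction map $E\to\pr^{-1}V$ is an isomorphism above the front, so $V$ is locally constant. Over an ordinary point of $B'$, the cone of the map from the stalk just below a jump to the stalk just above it is the microstalk. So on such a line all stalks of $E$ are finite dimensional, lie in degree zero, and inject into $V$. By local constancy and density this holds everywhere off the front. It also holds on the front, where the stalk equals the stalk just below. Hence $(V,E)$ is a filtered local system.

Finally, over an ordinary point the graded pieces of the filtration are the microstalks. This gives the last assertion.
\end{proof}

\subsection{The codimension-three theorem}

\begin{thm}\label{thm:main}
Let $\bk$ be any field, $U\subset\Lambda$ an open subset, and $Y\subset U$ a closed analytic subset of codimension at least $c$. Let $\rho:\muP_\Lambda(U)\to\muP_\Lambda(U\setminus Y)$ be the restriction functor.
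\begin{enumerate}
\item If $c\geq1$, then $\rho$ is faithful.
\item If $c\geq2$, then $\rho$ is fully faithful.
\item If $c\geq3$, then $\rho$ is an equivalence.
\item If $c\geq2$, every object with an injective morphism to some $\rho(M)$ lies in the essential image of $\rho$.
\end{enumerate}
\end{thm}

\begin{proof}
We prove the assertions in order. Given the preceding ones, each of them is local on $U$, because $\muP_\Lambda$ is a stack. So we may assume that $U=L$ is finite over $B$ as above.

The set $Z=\pi(Y)$ is analytic, and both $Z$ and $\pi^{-1}(Z)$ have codimension at least $c$. It suffices to treat $\pi^{-1}(Z)$ in place of $Y$. For (1) this is clear. For the other assertions, apply the preceding ones to the restriction from $L\setminus Y$ to $L\setminus\pi^{-1}(Z)$. By filtering $Z$ by its successive singular loci, we may further assume that $Z$ is smooth.

We now work near a point $b\in Z$. After shrinking $B$, the space $L$ is a disjoint union of pieces each having a single point above $b$, and we treat these separately. In suitable coordinates we are in the situation of section \ref{s:ext}. By proposition \ref{prop:equiv}, we must prove the assertions for $\Fil_0$ and the subset $Z$, near $b$.

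Objects and morphisms of $\Fil_0$ which are defined at $b$ come from $\Fil$ near $b$. Thus (1) follows from proposition \ref{prop:lift}(1). In the remaining cases, proposition \ref{prop:lift} lifts the given morphism or object to $\Fil(W\setminus Z)$, and lemma \ref{lem:ext} extends it to $W$. Its image in $\Fil_0(W)$ is the desired extension.
\end{proof}

\subsection{Applications to perverse sheaves}
Assume now that $\Lambda$ is closed in $T^*X$. Let $\mathrm P_\Lambda(X,\bk)$ be the category of perverse sheaves with microsupport in $\Lambda$.

\begin{cor}\label{cor:global}
Let $Y\subset\Lambda$ be closed analytic. If $Y$ has codimension at least three, then $\mathrm P_\Lambda(X,\bk)\to\muP_\Lambda(\Lambda\setminus Y)$ is an equivalence. If $Y$ has codimension at least two, this functor is fully faithful and induces bijections on subobjects.
\end{cor}

\begin{proof}
We recall why $\mathrm P_\Lambda(X,\bk)=\muP_\Lambda(\Lambda)$. The stalk of the prestack $D^b(X;-)$ at $(x,0)$ is the category of germs of complexes at $x$. By the microlocal criteria for constructibility and perversity \cite[\S 8.5, Theorem 10.3.12]{KS}, the restriction of $\muP_\Lambda$ to the zero section is the stack of perverse sheaves with microsupport in $\Lambda$. So each global object agrees with a perverse sheaf along the zero section. The sheaves of morphisms are locally of the form $H^0\muhom$, hence conic. Their sections therefore extend uniquely from the zero section, which proves the claim.

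Microstalks are exact on perverse sheaves and detect the zero object. So injective morphisms are the monomorphisms, and the result follows from theorem \ref{thm:main}.
\end{proof}

In particular, Jordan--H\"older multiplicities of modular perverse sheaves can be computed after deleting any subset of codimension two from $\Lambda$.

\begin{cor}\label{cor:F2}
Let $S\subset X$ be an irreducible closed analytic subset, and let $\Lambda=\overline{T^*_{S_{\mathrm{reg}}}X}$. If the singular locus of $\Lambda$ has codimension at least three, the characteristic cycle of $\IC(S,\F_2)$ is $[\Lambda]$.
\end{cor}

\begin{proof}
Near a smooth point of $\Lambda$ we may take $\pi$ to be an isomorphism. Proposition \ref{prop:equiv} then identifies $\muP_\Lambda$ locally with the stack of local systems. So objects with one-dimensional microstalk exist locally, are locally isomorphic, and have automorphism group $\F_2^\times=1$. They glue to an object on the smooth locus of $\Lambda$.

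By corollary \ref{cor:global}, this object comes from a perverse sheaf with characteristic cycle $[\Lambda]$. Characteristic cycles of nonzero perverse sheaves are nonzero and effective, so this perverse sheaf is simple. It has support $S$ and generic rank one, hence it is $\IC(S,\F_2)$.
\end{proof}

\begin{ex}
Let $S\subset\C^n$ be a nondegenerate quadric cone, with $n\geq3$. Its conormal variety is the cone over the product of $\mathbb P^1$ with a smooth quadric, so corollary \ref{cor:F2} applies. For $n=3$ this recovers a known modular phenomenon; compare \cite{VW}. In that case the local Euler obstruction at the vertex is $0$ and $\IC(S,\C)=\C_S[2]$, so the characteristic cycle over $\C$ is reducible.
\end{ex}

\begin{rk}
Suppose that a torus $T$ acts on $X$ as in \cite{Go}. By theorem \ref{thm:main}(1), whether Verdier's monodromy acts on a perverse sheaf through a given character can be tested on the smooth locus of its microsupport. So corollary \ref{cor:global} also reduces the monodromic categories of \cite{Go} to data in codimension at most two.
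\end{rk}

\end{document}
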